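\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\res}{\mathfrak{e}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Sharp threshold for the continuum limit]{The sharp threshold for the continuum limit of discrete NLS with long-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic discrete Schr\"odinger equation on $h\Z$ with interactions that decay like $|x-y|^{-1-2s}$. Kirkpatrick, Lenzmann and Staffilani proved that its finite-energy solutions have a continuum limit when $s>\frac12$, and they expected the same down to the energy-critical exponent $s=\frac14$. We show that the true threshold is $s=\frac13$.

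For $s\geq\frac13$ the limit exists for every datum of finite energy. For $s<\frac13$ there is a dense set of such data for which the lattice solutions have no limit, even as distributions, on any time interval $(0,T)$. Their limit points form a continuum of distinct finite-energy solutions of the fractional NLS. In particular, for $\frac14<s<\frac13$, uniqueness in the energy class fails for an equation that is defocusing and energy-subcritical.
\end{abstract}

\maketitle

\section{Introduction}

Fractional Schr\"odinger equations are widely used as continuum models for lattices with long-range coupling. This paper determines, for the basic one-dimensional model, exactly when this description is valid for all data of finite energy. The model is
\begin{equation}\label{model}
i\frac{d}{dt}u_h(t,x)=h\sum_{y\in h\Z,\ y\neq x}\frac{u_h(t,x)-u_h(t,y)}{|x-y|^{1+2s}}+|u_h(t,x)|^2u_h(t,x),\qquad x\in h\Z,
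\end{equation}
with $0<s<1$. Its formal limit as $h\to0^+$ is
\begin{equation}\label{formal}
i\partial_tu=c_s(-\Delta)^su+|u|^2u,\qquad x\in\R .
\end{equation}
Equation \eqref{formal} is energy-subcritical for $s>\frac14$. At $s=\frac14$ it is the Majda--McLaughlin--Tabak model \cite{MMT}.

Kirkpatrick, Lenzmann and Staffilani \cite{KLS} justified the limit for $s>\frac12$, for all data in $H^s(\R)$ and a large class of interactions. In the remark after their main theorem they stated that they expected convergence for $\frac14\leq s\leq\frac12$ as well. They also noted that well-posedness in $H^s$ was open for $s<\frac12$, so that the limit might depend on the subsequence. Hong and Yang \cite{HY} later proved strong convergence for $s>\frac13$, $s\neq\frac12$, when the lattice operator is a power of the discrete Laplacian. To our knowledge, neither the continuum limit for finite-energy data nor uniqueness in the energy class had been decided for any $s\leq\frac13$.

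Theorem \ref{thm:main} settles both questions for the defocusing equation.
\begin{itemize}
\item For $\frac13\leq s\leq\frac12$, finite-energy solutions of \eqref{formal} are unique. The continuum limit holds for the whole class of interactions in \cite{KLS}.
\item For $0<s<\frac13$, the solutions of \eqref{model} fail to converge for a dense set of finite-energy data. Each of these data has a continuum of finite-energy solutions of \eqref{formal}, all of them limits of lattice solutions.
\end{itemize}
Thus the expectation in \cite{KLS} is false for $\frac14\leq s<\frac13$.

Earlier ill-posedness results for \eqref{formal} concern norm inflation or the failure of uniform continuity of the flow; see \cite{CHKL,CP}. The non-unique solutions of the cubic NLS in \cite{Ch,P} are singular and have infinite energy. For the focusing equation, there is numerical evidence that certain regularizations fail to select a solution after blowup \cite{R}. In our examples the energy is coercive and bounded, the datum is fixed, and the only parameter is the mesh size.

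\section{Formulation of the Main Result}

Let $0<s\leq\frac12$, and write $a=2s$, $D=-i\partial_x$ and $F(u)=|u|^2u$. For a sequence $J=(J_n)_{n\geq1}$ with $J_n\geq0$, put
$$
\omega(\kappa)=2\sum_{n\geq1}J_n(1-\cos n\kappa),\qquad \omega_h(\xi)=h^{-a}\omega(h\xi).
$$
We consider the problem
\begin{equation}\label{lattice}
i\partial_tu_h=\omega_h(D)u_h+F(u_h),\qquad u_h(0)=\mathsf A_hv\quad\mbox{on }h\Z,
\end{equation}
where $\mathsf A_hv(x)=\int_0^1v(x+rh)\,dr$ is the cell average used in \cite{KLS,HY}. We write $I_h$ for piecewise linear interpolation.

\begin{defin}
We call $J$ {\bf admissible} if $J_1>0$ and $n^{1+2s}J_n$ has a finite positive limit. In this case $\omega(\kappa)/|\kappa|^a$ tends to some $c_J>0$ as $\kappa\to0$; see \cite[Appendix A]{KLS}. We call $J$ {\bf regular} if, in addition, $\omega$ is smooth off $2\pi\Z$ and
\begin{equation}\label{regular}
\big|\partial_\kappa^m(\omega(\kappa)-c_J|\kappa|^a)\big|\leq C_m|\kappa|^{2-m}\qquad\mbox{for }0<|\kappa|\leq\pi,\ m\geq0.
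\end{equation}
\end{defin}

The kernel $J_n=n^{-1-2s}$ of \eqref{model} is regular. Indeed, by the classical expansion of the polylogarithm, $\omega(\kappa)-c_J|\kappa|^a$ is then even and analytic for $|\kappa|<2\pi$. The kernel in \cite{HY}, for which $\omega(\kappa)=|2\sin(\kappa/2)|^a$, is regular too.

After rescaling time and amplitude we assume $c_J=1$, and we set $\omega_0(\xi)=|\xi|^a$. The limiting problem is
\begin{equation}\label{fnls}
i\partial_tu=|D|^au+F(u),\qquad u(0)=v .
\end{equation}
A {\em finite-energy solution} is a weakly continuous distributional solution in $L^\infty_t(H^s\cap L^4)$. Note that $H^s\cap L^4=H^s$ for $s\geq\frac14$. The following fact is proved in Appendix \ref{app:compact}.

\begin{prop}\label{prop:compact}
Let $J$ be admissible and $v\in H^s\cap L^4$. Then $u_h$ is bounded in $L^2_h\cap L^4_h$, uniformly in $t$ and $h$. Every sequence $h\to0^+$ has a subsequence along which $I_hu_h$ converges to a finite-energy solution $u$ of \eqref{fnls}. The convergence is strong in $C([0,T];L^2)$ and weak-$*$ in $L^\infty([0,T];H^s)$ for every $T$. The mass of $u$ is conserved, and its energy never exceeds that of $v$.
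\end{prop}

\begin{thm}[Sharp threshold]\label{thm:main}\

{\rm(i)} Let $\frac13\leq s\leq\frac12$, let $J$ be admissible, and let $v\in H^s(\R)$. Then \eqref{fnls} has exactly one finite-energy solution $u$. As $h\to0^+$, the whole family $I_hu_h$ converges to $u$ in the sense of Proposition \ref{prop:compact}.

{\rm(ii)} Let $0<s<\frac13$, let $J$ be regular, and let $s\leq\sigma<\frac{1-s}2$. There is a dense set of data $v\in H^\sigma\cap L^4$ with the following property. For every $T>0$, the family $I_hu_h$ has no limit in $\mathcal D'((0,T)\times\R)$ as $h\to0^+$. Its limit points include a continuum of finite-energy solutions of \eqref{fnls} that are pairwise distinct on $[0,T]$.
\end{thm}

\begin{remark}
1.) Together with \cite{KLS}, the theorem shows that \eqref{model} has a continuum limit for all finite-energy data if and only if $s\geq\frac13$.

2.) The exponent $\frac{1-s}{2}$ is the regularity at which the Strichartz estimate \eqref{strichartz} gives local well-posedness by contraction. It exceeds $s$ exactly when $s<\frac13$.

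3.) The data in (ii) are smooth and integrable, but unbounded as $x\to+\infty$. We do not claim that the limit solutions conserve energy, and we do not treat the focusing equation.
\end{remark}

Let us describe the mechanism behind (ii). Since $|\xi|^a$ is concave, wave trains of the defocusing equation are modulationally unstable \cite{BF}. A packet of frequency $N$ and amplitude $\sqrt\lambda$ amplifies the sidebands $N\pm k$, with $k\sim\sqrt\lambda N^{1-s}$, at the rate $\lambda$. It must be somewhat wider than $1/k$, so its energy is roughly $\sqrt\lambda N^{3s-1}$. For $s<\frac13$ a finite amount of energy therefore pays for infinitely many such packets, with $\lambda\to\infty$.

We place these packets far apart and add two weak waves to each. The first converts a spatially uniform field into a sideband. The second converts the amplified sideband back to frequency zero, and the tail of the interaction carries the result to the next packet. A signal can then pass through the whole chain in finite time. Finally, we add tiny oscillations that alias to a sideband on certain lattices. These lattices start a signal, while certain others do not.

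The idea that errors cross infinitely many scales in finite time goes back to Lorenz \cite{L}; see \cite{MR,Ch,CoP} for rigorous cascades in other settings. We also use approximate solutions of high order, as in Grenier \cite{G}, and a relative energy, as in weak--strong uniqueness arguments \cite{St}. The main difficulty here is that each packet leaves the perturbative regime soon after it has passed on the signal. From then on we know only the conservation laws for it, and the remaining packets must be insensitive to whatever it does.

\subsection*{Plan of the Paper}
Section \ref{sec:prelim} contains a localized stability estimate and the definition of the datum. Section \ref{sec:block} constructs approximate solutions near one packet. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The appendices contain the compactness and uniqueness arguments needed for part (i).

\section{Preliminaries}\label{sec:prelim}

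In this section and the next, $0<a<\frac23$ and $J$ is regular.

\subsection{Notation and kernel bounds}
Fix an even $\psi\in C_0^\infty(-2,2)$ with $0\leq\psi\leq1$ and $\psi=1$ on $[-1,1]$. The real derivatives of $F$ are
$$
F'(U)w=2|U|^2w+U^2\bar w,\qquad F''(U)(w,z)=2(\bar Uwz+U\bar wz+Uw\bar z).
$$
The lattice spaces $L^r_h$ and $H^r_h$ are those of \cite{KLS}. Restriction to $h\Z$ is bounded from $H^1(\R)$ to $H^1_h$, uniformly in $h\leq1$, and it commutes with $\omega_h(D)$. We may therefore build approximate solutions on $\R$. For these we use the symbol
$$
\varpi(\xi)=\psi(h\xi)\omega_h(\xi),\qquad |\partial^m\varpi(\xi)|\leq C_m|\xi|^{a-m}.
$$

A dyadic decomposition and integration by parts give the following bounds for $|t|\leq1$ and $|x|\geq\frac12$, uniformly in $h$. The kernels of $\varpi(D)$ and $e^{-it\varpi(D)}$, and their $x$-derivatives, are
\begin{equation}\label{kernel}
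O(|x|^{-1-a}).
\end{equation}
The kernel of $(1-\psi(D))e^{-it\varpi(D)}$ is $O(|x|^{-m})$ for every $m$.

For $\ell\geq1$ we split the lattice operator as $\omega_h(D)=\cA_\ell+\cL_\ell$, where $\cL_\ell$ has the symbol $\psi(\ell\xi)\omega_h(\xi)$ on $|\xi|\leq\pi/h$. Then $\cA_\ell\geq0$. By the same argument, its kernel satisfies
\begin{equation}\label{kernelA}
|\cA_\ell(x)|\leq C_m|x|^{-1-a}\langle x/\ell\rangle^{-m}\qquad\mbox{for }x\in h\Z\setminus\{0\},\ m\geq0 .
\end{equation}

\subsection{A localized stability estimate}
The next lemma treats the long-range term $\cL_\ell u$ as a given force. It is essential that the growth rate is $\|U\|_\infty^2$, with constant one.

\begin{lemma}\label{lem:stab}
Let $\ell,K\geq1$ and $T\leq1$. Let $u$ solve the equation in \eqref{lattice}, let $U:[0,T]\to L^2_h$ be Lipschitz, and put
$$
\res=i\partial_tU-\cA_\ell U-F(U)-\cL_\ell u .
$$
Suppose that $\|U\|_\infty^2\leq\lambda$, that $\|U\|_{L^2_h}+\|U\|_\infty+\|\partial_tU\|_\infty\leq\Lambda$, and that $|U|\leq\Lambda^{-2}$ for $|x|\geq\ell$. Set
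$$
\Xi=e^{\lambda T}\Big(\|\langle x/\ell\rangle^{-K}(u-U)(0)\|_{H^1_h}+\int_0^Te^{-\lambda t}\|\res(t)\|_{H^1_h}\,dt\Big).
$$
There are $C_0(s)$ and $\Lambda_0(J,K)$ such that, if $\Lambda\geq\Lambda_0$ and $\Xi\leq\Lambda^{-C_0}$, then
$$
\sup_{0\leq t\leq T}\|F(u)-F(U)\|_{L^1_h(|x|\leq\ell)}\leq\Lambda^3\,\Xi .
$$
\end{lemma}

\begin{proof}
In this proof $\int$ means $h\sum$. Put $w=u-U$, $\rho=\langle x/\ell\rangle^{-2K}$, $z=\rho w$ and $\Delta=F(U+w)-F(U)$. Then
$$
i\partial_tz=\cA_\ell z+\rho\Delta+\mathcal Cz-\rho\res,\qquad \mathcal C=\rho\cA_\ell\rho^{-1}-\cA_\ell .
$$
The function $x\mapsto\rho(x)/\rho(x-r)-1$ has $W^{1,\infty}$ norm $O(|r/\ell|\langle r/\ell\rangle^{2K})$. Since $a<1$, the bound \eqref{kernelA} shows that $\mathcal C$ is an absolutely convergent superposition of translations times such multipliers. Hence $\mathcal C$ is uniformly bounded on $L^2_h$ and $H^1_h$, and so on $H^s_h$. Likewise $\|\rho^{-1/2}\mathcal Cz\|_4\lesssim\|\rho^{1/2}w\|_4$.

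The relative potential energy is
$$
G=\tfrac14|U+w|^4-\tfrac14|U|^4-\mathrm{Re}\,\overline{F(U)}w=\tfrac12|U|^2|w|^2+\big(\mathrm{Re}\,\bar Uw+\tfrac12|w|^2\big)^2\gtrsim|w|^4 .
$$
Let $H=\frac12\langle\cA_\ell z,z\rangle+\int\rho^2G$ and $Y=\Lambda^4\|z\|_2^2+H$. Then $Y\gtrsim\|z\|_{H^s_h}^2+\|\rho^{1/2}w\|_4^4$. By Cauchy--Schwarz,
\begin{equation}\label{cubic}
\Lambda^2\int\rho^2|w|^3\lesssim Y .
\end{equation}
As long as $Y\leq1$, the bounds on $\mathcal C$ and $|\Delta|\lesssim\Lambda^2|w|+|w|^3$ give
\begin{align*}
\dot H&=\mathrm{Re}\,\langle\cA_\ell z+\rho\Delta,-i(\mathcal Cz-\rho\res)\rangle+O\Big(\int\rho^2(\Lambda^2|w|^2+\Lambda|w|^3)\Big)\\
&\lesssim Y+Y^{1/2}\|\res\|_{H^1_h}.
\end{align*}
Next, $\mathrm{Im}(\bar w\Delta)=(2\,\mathrm{Re}\,\bar Uw+|w|^2)\,\mathrm{Im}(\bar wU)\leq|U|^2|w|^2+|U||w|^3$. Therefore
$$
\frac d{dt}\|z\|_2^2\leq(2\lambda+C)\|z\|_2^2+2\int\rho^2|U||w|^3+2\|z\|_2\|\res\|_2 .
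$$
By \eqref{cubic}, the region $|x|\geq\ell$ contributes $O(\Lambda^{-4}Y)$ to the integral. On $|x|\leq\ell$ we have $\rho\sim1$. Choose $r\in(2,3)$ with $H^s_h\subset L^r_h$ and interpolate $L^3$ between $L^r$ and $L^4$. This gives $\int_{|x|\leq\ell}|w|^3\lesssim Y^{1+\theta}$ for some $\theta=\theta(s)>0$. Thus, while $\Lambda^5Y^\theta\leq1$,
$$
\dot Y\leq(2\lambda+C)Y+C\Lambda^2\|\res\|_{H^1_h}Y^{1/2}.
$$
If $C_0$ is large, Gronwall's lemma and continuity give $Y^{1/2}\lesssim\Lambda^2\Xi$ on $[0,T]$. Finally, $\|\Delta\|_{L^1_h(|x|\leq\ell)}\lesssim\Lambda^2\|z\|_2+Y\lesssim Y^{1/2}$.
\end{proof}

\subsection{The initial datum}
Fix $\sigma\in[s,\frac{1-s}2)$ and $v_0\in C_0^\infty(\R)$. Choose $0<\gamma\leq a/20$ with $2\sigma+2\gamma<1-s$. We then choose large numbers $P$, $R$ and $N_1$, in this order.

In expressions such as $N^C$ and $N^{-c}$, the positive exponents $C,c$ depend only on $s$ and $\gamma$. The symbol $N^{O(1)}$ denotes a number between $N^{-C}$ and $N^C$. Multiplicative constants may also depend on $J,P,R,v_0$. The symbol $o(1)$ refers to $N_1\to\infty$.

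To a frequency $N$ we associate
$$
\lambda=N^\gamma,\qquad \tfrac12a(1-a)N^{a-2}k^2=\lambda,\qquad p=N-k,\qquad L=\lambda/k,
$$
and
$$
\Omega^+_h=2\omega_h(N)-\omega_h(2N-k)-k\omega_h'(N),\qquad \Omega^-_h=\omega_h(k)-k\omega_h'(N).
$$
Thus $k\sim N^{1/b}$, where $1/b=1-\frac{a-\gamma}2$, and
\begin{equation}\label{b}
1<b<\min\{\tfrac32,\,1+a\}.
\end{equation}
We have $\Omega_0^+\sim N^a$ and $\Omega_0^-\sim k^a$. So we can define $N_{j+1}$ from $N_j$ by requiring
$$
\Omega_0^-(N_{j+1})=\Omega_0^+(N_j).
$$
Then $k_{j+1}\sim N_j$ and $N_{j+1}\sim N_j^b$. Our mesh sizes are
$$
h_n=2\pi\big\lceil N_{n+1}^{a/8}\big\rceil\big/p_{n+1}.
$$
Since $h_jN_j\sim N_j^{-b(3a/8-\gamma/2)}$ and $b(2-a)\geq1.9$, we have
\begin{equation}\label{mesh}
(h_nN_j)^{2-a}\leq N_j^{-3a/5}\quad\mbox{and}\quad h_n^{2-a}N_jk_j\leq1\qquad\mbox{for }j\leq n .
\end{equation}
By \eqref{regular}, the frequencies therefore still match on the lattice:
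\begin{equation}\label{match}
|\Omega^-_{h_n}(N_{j+1})-\Omega^+_{h_n}(N_j)|\lesssim1\qquad\mbox{for }j<n .
\end{equation}

Next we define positions, sizes and times by
\begin{gather*}
X_j=N_j^R,\qquad \nu_j=X_j^{-1-a},\qquad \ell_j=X_{j+1}/N_{j+1},\qquad \delta_j=\nu_{j+1}N_{j+1}^{-4P},\\
\eps_j=\nu_j^{1/2}\delta_j,\qquad \eps_je^{\lambda_j\tau_j}=N_j^{-3P},\qquad T_j=\tau_j+4/\lambda_j .
\end{gather*}
Note that $\lambda_jT_j\sim\log N_j$ and $\lambda_jT_{j+1}\leq N_j^{-c}$. For $R$ large in terms of $P$, a comparison of the powers of $X_j$, using \eqref{b}, gives
\begin{gather}
\nu_j^2+\nu_j\ell_j^{-1/2-a}\leq N_j^{-9P}\eps_j,\label{size1}\\
X_j\ell_j^{-2-a}+\ell_j^{-1-2a}\leq N_{j+1}^{-3P}\delta_j,\qquad \ell_j^{-1-a}\leq N_j^{-6P}\nu_j,\qquad \eps_j\leq\nu_j\leq N_{j+1}^{-6P}.\label{size2}
\end{gather}

We drop the index $j$ when it is fixed. Put
\begin{gather*}
q_+=\nu^{1/2},\quad q_-=N^{-P},\quad (\lambda_+,\tau_+)=(\lambda_{j+1},\tau_{j+1}),\quad(\lambda_-,\tau_-)=(\lambda,\tau),\\
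c_\pm=\omega_0'(N\pm p)-\omega_0'(N),\qquad \psi_\pm(t)=\psi(\lambda_\pm(t-\tau_\pm)),\qquad \beta(y)=\psi(y/L).
\end{gather*}
Thus $-c_+\sim N^{a-1}$ and $c_-\sim k^{a-1}$. With $y=x-X$, the $j$-th {\em block} is
\begin{equation}\label{block}
v_j=e^{iNy}\Big[\sqrt\lambda\,\beta+q_+e^{ipy}\psi_+\Big(\frac{-y}{c_+}\Big)+q_-e^{-ipy}\psi_-\Big(\frac{-y}{c_-}\Big)+\mu_je^{2\pi ix/h_j}e^{-iky}\beta\Big].
\end{equation}
We call the four terms the {\em pump}, the {\em receiver}, the {\em transmitter} and the {\em seed}. The receiver crosses the pump at time $\tau_{j+1}$, and the transmitter crosses it at time $\tau_j$. The numbers $\mu_j$ are chosen in Section \ref{sec:proof}. They satisfy
\begin{equation}\label{mu}
0\leq\mu_j\leq N_j^C\eps_j .
\end{equation}

Our datum is $v=v_0+\sum_{j\geq1}v_j$. Each block is supported in $|x-X_j|\leq o(1)$. Since $\lambda LN^{2\sigma}\lesssim N^{-\gamma/2}$, the norms of $v_j$ in $H^\sigma$, $L^1$ and $L^4$ are at most $N_j^{-c}$. Hence $v-v_0=o(1)$ in these spaces.

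\section{Approximate Solutions and A-Priori Bounds}\label{sec:block}

Throughout this section $h=h_n$. Unless stated otherwise, $j\leq n$ is fixed and $0\leq t\leq T=T_j$. All estimates are uniform in $j$ and $n$.

\subsection{Waves in the frame of the pump}
We write a function of $(t,x)$ as $e^{iN(x-X)-i\varpi(N)t}$ times a function of $t$ and $y=x-X-\varpi'(N)t$. The equation with symbol $\varpi$ becomes
\begin{equation}\label{frame}
i\partial_tu=\tom(D)u+F(u),\qquad \tom(\eta)=\varpi(N+\eta)-\varpi(N)-\varpi'(N)\eta .
\end{equation}
Let $\vt_\eta=\eta y-\tom(\eta)t$ and $\Omega^\pm=\Omega^\pm_h$. A function $E(t,x)$ becomes $\tilde E=e^{i\vt_{-N}}E$ in this frame, and
\begin{equation}\label{phases}
\vt_p+\vt_{-N}=-ky+\Omega^+t,\qquad \vt_{-p}-ky=\vt_{-N}-\Omega^-t .
\end{equation}

For $\alpha=\alpha(t)>0$ we write $g=\cO(\alpha)$ if
$$
\|(L\partial_y)^mg(t)\|_{L^2}\leq C_{m,\theta}N^\theta L^{1/2}\alpha(t)\qquad\mbox{for all }m\geq0,\ \theta>0 .
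$$
Such bounds imply the corresponding $L^\infty$ bounds. They are multiplicative, and they absorb powers of $\lambda T$.

A {\em wave} of size $\cO(\alpha)$ is a finite sum of terms $e^{i\eta y}g$ with $g=\cO(\alpha)$. We call $\eta$ the {\em offset} of the term and $N+\eta$ its {\em carrier}. All carriers below have modulus at most $\min\{N^2,N^{-c}/h\}$. An offset is {\em far} if $|\eta|\geq N/2$ and each of $N\pm\eta$ is either zero or of modulus at least $k/2$.

Every series below is truncated at a fixed high order. An error is {\em negligible} if it is $O(N^{-K})$ in $H^1$, where $K$ can be made as large as we wish by increasing these orders. We take $K$ large in terms of $R$, before choosing $N_1$. Equations and support statements for waves are understood up to negligible errors. In particular, $\varpi(D)$ and $\omega_h(D)$ agree on waves.

Let $\chi=\psi(y/2L)$ and $Gg(t)=-i\int_0^te^{-i(t-t')\tom(D)}g(t')\,dt'$.

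\begin{lemma}\label{lem:free}
Consider waves with a far offset $\eta$, and let $\alpha$ be nondecreasing.

{\rm(a)} $G$ maps $\cO(\alpha)$ to $\cO(\lambda^{-1}\alpha)$, and $\chi G\chi$ maps $\cO(\alpha)$ to $\cO(\lambda^{-3}\alpha)$.

{\rm(b)} Suppose that the carrier is nonzero. Then $e^{-it\tom(D)}$ shifts supports by $t\tom'(\eta)(1+O(N^{-c}))+O(L)$. Moreover, only times $t-t'\leq\lambda^{-3}$ contribute to $\chi G\chi$.
\end{lemma}

\begin{proof}
The bound for $G$ follows from unitarity. For the other claims we may insert a smooth cutoff to frequencies within $k_*=kN^{-\gamma/2}$ of the carrier $\xi_0$, because $k_*L=N^{\gamma/2}$.

If $\xi_0\neq0$, then $|\tom'(\eta)|\sim|\xi_0|^{a-1}+N^{a-1}$. On the support of the cutoff, $\tom'$ varies by a factor $1+O(N^{-\gamma/2})$. Suppose that $|y-t\tom'(\eta)|\geq N^{-\gamma/4}t|\tom'(\eta)|+L$. Then each integration by parts in the kernel gains $(k_*|y-t\tom'(\eta)|)^{-1}\leq N^{-\gamma/2}$. Since $\lambda^{-3}N^{a-1}\gg L$, this proves (b), and also (a) for such carriers.

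If $\xi_0=0$, let $t\geq\lambda^{-3}$ and $|y|\leq8L$. On a dyadic piece $|\xi|\sim\mu\lesssim k_*$ the phase has derivative of size $t\mu^{a-1}$. Hence the kernel is bounded by $C\sum_\mu\mu\langle t\mu^a\rangle^{-m}\lesssim t^{-1/a}$. So the localized propagator has norm $O(L\lambda^{3/a})=O(\lambda^{-3})$ for these $t$. This gives (a).
\end{proof}

\subsection{The pump and its linearization}

\begin{lemma}\label{lem:pump}
There is a solution $\varphi$ of \eqref{frame}, up to a negligible error, whose datum is the averaged pump. It is supported in $|y|\leq2L$, and
\begin{equation}\label{pump}
\varphi=\sqrt\lambda\,\big(\beta e^{-i\lambda\beta^2t}+\cO(N^{-c})\big),\qquad \partial_t^m\varphi=\cO(\lambda^{m+1/2}).
\end{equation}
The operator $\cP=i\partial_t-\tom(D)-F'(\varphi)$ has the following properties.

{\rm(a)} Suppose that $w(0)=\cO(\alpha)$ and $g=\cO(\lambda\alpha)$, with $\alpha$ nondecreasing, and that all offsets are zero or far. Then $\cP w=g$ has a solution $w=\cO(\alpha)$. Its value at time $t$ depends on $g$ only through $g|_{[0,t]}$.

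{\rm(b)} Suppose that $S(0)=\cO(\alpha_0)$ and $g=\cO(\alpha)$ have offsets $\pm k$. Then the exact solution of $\cP S=g$ is a wave with offsets $\pm k$, and
$$
S=\cO\Big(e^{\lambda t}\alpha_0+\int_0^te^{\lambda(t-t')}\alpha(t')\,dt'\Big).
$$
\end{lemma}

\begin{proof}
The datum is $\varphi_{\rm in}=\sqrt\lambda\int_0^1e^{ihNr}\beta(y+rh)\,dr=\sqrt\lambda(\beta+\cO(N^{-c}))$. Let $\varphi_0=\varphi_{\rm in}e^{-it|\varphi_{\rm in}|^2}$ and $\cP_0=i\partial_t-F'(\varphi_0)$. The solution of $\cP_0w=0$ with datum $w_0$ is
$$
e^{-it|\varphi_{\rm in}|^2}\big(w_0-2it\varphi_{\rm in}\mathrm{Re}(\bar\varphi_{\rm in}w_0)\big).
$$
Thus $\cP_0^{-1}$ is local in $y$ and maps $\cO(\lambda\alpha)$ to $\cO(\alpha)$.

Since $|\tom(\eta)|\lesssim N^{a-2}\eta^2$, the operator $\tom(D)$ maps $\cO(\alpha)$ to $\cO(\alpha/\lambda)$ at offset zero. There we may replace it by a Taylor polynomial, which preserves supports. Write $\varphi=\varphi_0+r$ and iterate
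$$
r=\cP_0^{-1}\big[\tom(D)(\varphi_0+r)+F(\varphi_0+r)-F(\varphi_0)-F'(\varphi_0)r\big].
$$
The first iterate is $\cO(\lambda^{-3/2})$, and each step gains $\lambda^{-2}$. This gives $\varphi$ and \eqref{pump}. The same iteration proves (a) at offset zero.

For far offsets we use the series
\begin{equation}\label{born}
w=\sum_{m\geq0}(GF'(\varphi))^mw_0,\qquad w_0=e^{-it\tom(D)}w(0)+Gg .
\end{equation}
The operator $F'(\varphi)=\chi F'(\varphi)\chi$ has size $\lambda$ and sends the offset $\eta$ to $\pm\eta$. By Lemma \ref{lem:free}, the term $m=1$ is $\cO(\alpha)$ and each later term gains $\lambda^{-2}$. This proves (a). It also shows that
\begin{equation}\label{bornloc}
\chi w_0=\cO(\alpha')\quad\Longrightarrow\quad\chi(w-w_0)=\cO(\lambda^{-2}\alpha').
\end{equation}

For (b), write $S=e^{iky}S_++e^{-iky}S_-$ and solve
$$
i\partial_tS_\pm=\big(\tom(\pm k+D)+2|\varphi|^2\big)S_\pm+\varphi^2\bar S_\mp+g_\pm .
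$$
The operator in parentheses is self-adjoint. So the $L^2$ norm of $(S_+,S_-)$ grows at most at the rate $\|\varphi\|_\infty^2\leq\lambda(1+N^{-c})$. Commuting with $L\partial_y$ produces lower-order terms, which cost powers of $\lambda T$.
\end{proof}

\subsection{The block without its seed}
Let $Q^+$ and $Q^-$ be the solutions \eqref{born} of $\cP Q^\pm=0$ whose data are the averaged receiver and transmitter. They have the form
$$
Q^\pm=e^{i\vt_{\pm p}}A^\pm+e^{-i\vt_{\pm p}}\tilde A^\pm=\cO(N^{1/2}q_\pm).
$$

\begin{lemma}\label{lem:block}
{\rm(a)} We have $\chi A^\pm=q_\pm(\chi\psi_\pm(t)+\cO(N^{-c}))$ and $\chi\tilde A^\pm=\cO(N^{-c}q_\pm)$. The $m$-th time derivatives of these functions are $\cO(\lambda_\pm^mq_\pm)$. All of them are negligible unless $|t-\tau_\pm|\leq3/\lambda_\pm$.

{\rm(b)} There is a wave $\Phi$ solving \eqref{frame} whose datum is the averaged block without its seed. It is supported in $|x-X|\leq1$, its carriers lie in $k+p\Z$, and
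\begin{align}
\Phi&=\varphi+Q^-+\cO(N^{C-2P})&&\mbox{for }t\leq T,\label{Phi1}\\
\Phi&=\varphi+Q^++Z+\cO(N^C\nu)&&\mbox{for }t\leq\tau/2 .\label{Phi2}
\end{align}
Here $Z=\cO(N^{C-P})$ is a solution of \eqref{frame} on $[0,T]$ with carrier $k$, supported in $|x-X|\leq1$. For $t\leq\tau/2$ it is supported in $y\leq-c_-\tau/3$, and $Z\varphi$ and $ZQ^+$ are negligible.
\end{lemma}

\begin{proof}
(a) The envelope of the datum has its Fourier transform concentrated on $|\xi|\lesssim\lambda_\pm/|c_\pm|\leq N^{-c}/L$. By \eqref{regular} and \eqref{mesh}, on this scale
$$
\tom(\pm p+\xi)-\tom(\pm p)=c_\pm\xi+O(1).
$$
Thus the free wave has the envelope $q_\pm(\psi_\pm(t-y/c_\pm)+O(N^{-c}))$, and its time derivatives cost $\lambda_\pm$. By Lemma \ref{lem:free}(b), it meets the support of $\chi$ only for $|t-\tau_\pm|\leq2.5/\lambda_\pm$.

The other terms of \eqref{born} are small on the support of $\chi$ by \eqref{bornloc}. Each of them prolongs this time window by $\lambda^{-3}\ll1/\lambda_\pm$. Their forces vanish near $t=0$, so time derivatives commute with $G$.

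(b) We solve \eqref{frame} by a power series in $(q_+,q_-)$ that starts with $\varphi+Q^++Q^-$. Each further coefficient solves $\cP w=g$, where $g$ is a sum of products of earlier coefficients. All offsets lie in $p\Z$, so Lemma \ref{lem:pump}(a) applies. By induction, a coefficient of degree $m\geq1$ is $\cO(N^{m/2})$. No carrier vanishes, so supports move by $o(1)$. Since $q_+\leq q_-^2$, we obtain \eqref{Phi1}.

Let $Z$ be the analogous series for the transmitter alone, without the pump. It starts near $y=-c_-\tau$ and moves with velocity $c_-(1+o(1))$. The carriers of $Q^+$ are $2N-k$ and $k$. Both are positive, so $Q^+$ is supported in $y\geq-CN^{a-1}T$. Since $N^{a-1}T\ll c_-\tau$, the wave $Z$ meets neither $\varphi$ nor $Q^+$ for $t\leq\tau/2$.

By induction on the degree in $q_-$, for these times the terms of $\Phi$ of degree $0$ and $1$ in $q_+$ add up to $\varphi+Z$ and $Q^+$, respectively. As $q_+^2=\nu$, this is \eqref{Phi2}.
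\end{proof}

\subsection{Response to an external field}
A {\em field of size $\alpha$} is a function $E(t,x)$, continuous in $t$, with $|\partial_x^mE|\leq C_m\alpha$ on $|x-X|\leq2$. Its values elsewhere play no role in this subsection. Let $\Theta=N^{a(1-a/8)}$, so that
$$
k^a+\lambda_+\lesssim\Theta\leq N^{-c}\Omega^+ .
$$
A field or wave is {\em slow} if each time derivative multiplies its size by at most $\Theta$.

\begin{lemma}\label{lem:field}
Let $E$ be a field of size $\alpha$. There is a wave $w[E]=\cO(\alpha)$ with zero datum such that
$$
\cP w[E]=F'(\varphi)\tilde E+F'(Z)(\tilde E+w[E]).
$$
It depends real-linearly on $E$, and its value at time $t$ depends only on $E|_{[0,t]}$. Put $\Gamma[E]=F''(\varphi)(Q^+,\tilde E+w[E])$.

{\rm(a)} There is a wave $w^\flat[E]$ such that $\cP w^\flat[E]$ is the part of $\Gamma[E]$ with far offsets.

{\rm(b)} If $E$ is slow, there is a wave $w^\sharp[E]$ with $\cP w^\sharp[E]=\Gamma[E]$.

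Both waves have zero datum and size $\cO(N^Cq_+\alpha)$. Neither meets $Z$ for $t\leq\tau/2$.
\end{lemma}

\begin{proof}
Let $\mathcal V=F'(\varphi)+F'(Z)$ and $w[E]=\sum_{m\geq1}(G\mathcal V)^m\tilde E$. All carriers lie in $2N\Z+2k\Z$, with bounded coefficients, so all offsets are far. Each factor $F'(Z)$ gains $N^{C-2P}$, and two consecutive factors $F'(\varphi)$ gain $\lambda^{-2}$. This proves the first claim.

For $t\leq\tau/2$, carriers $2N+O(k)$ are created only at the pump. They move with speed $O(N^{a-1})$ and do not reach $Z$. Hence for these times the $m$-th term of the series has the form
$$
e^{i\vt_{-N}}w^{\rm lo}_m+e^{-i\vt_{-N}}w_m^{\rm hi},
$$
where $w_m^{\rm lo}$ and $w_m^{\rm hi}$ have offsets $O(k)$. The force $\Gamma[E]$ is supported in the pump and in the window $|t-\tau_+|\leq3/\lambda_+$. Its far part has carriers $3N+O(k)$ and $-N+O(k)$, which also move with speed $O(N^{a-1})$. So \eqref{born} proves (a).

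Now let $E$ be slow. We claim that $w_m^{\rm lo}$ and $\chi w_m^{\rm hi}$ are slow for $t\geq2m\lambda^{-3}$. The function $\varphi$ is slow, and so is $e^{-i\vt_{-N}}Z$, by its equation. By induction, the forces of the $m$-th term are slow for $t\geq2(m-1)\lambda^{-3}$. For $w_m^{\rm lo}$ the claim now follows from its equation, whose symbol $\varpi(\xi)-\varpi'(N)\xi$ is $O(k^a)$ for $|\xi|\lesssim k$. For $\chi w_m^{\rm hi}$ it follows from Lemma \ref{lem:free}(b), because $\chi G\chi$ is a convolution in time over an interval of length $\lambda^{-3}$.

Since $\lambda^{-3}\ll\tau_+$, the claim covers the whole window. By \eqref{phases}, the remaining part of $\Gamma[E]$ is therefore $e^{i\Omega^+t}g_1+e^{-i\Omega^+t}g_2$, where $g_1,g_2$ are slow and have offsets $O(k)$. On such functions $\cP$ acts as $(g_1,g_2)\mapsto(-\Omega^+g_1,\Omega^+g_2)$, plus an operator of size $\Theta$ that is local in time. We invert it by a Neumann series. The result is again supported in the pump and in the window. Adding $w^\flat[E]$ gives $w^\sharp[E]$.
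\end{proof}

\subsection{Amplification and emission}
We now define the linear map that carries the signal through the block. Let $g\in C[0,T_{j+1}]$, regarded as a field that is constant in $x$. Let $w^0$ be the solution \eqref{born} of $\cP w^0=F'(\varphi)\tilde g$ with zero datum. Let $\mathcal Gg$ be the part of $F''(\varphi)(Q^+,\tilde g+w^0)$ with offsets $\pm k$, extended by zero for $t>T_{j+1}$. Define $S[g]$ by
$$
\cP S[g]=\mathcal Gg,\qquad S[g](0)=0 .
$$

If $j=n$, then $e^{2\pi ix/h_j}=1$ on the lattice. So on $h\Z$ the averaged seed equals $\mu_n$ times
\begin{equation}\label{alias}
e^{-iky}\int_0^1e^{2\pi ir}e^{iphr}\beta(y+rh)\,dr=\frac{hp}{2\pi}e^{-iky}\big(\beta+\cO(N^{-c})\big).
\end{equation}
Let $S_*$ be the solution of $\cP S_*=0$ with this datum.

For a wave $S$ with offsets $\pm k$, let $B[S]$ be the solution \eqref{born} of $\cP B=F''(\varphi)(Q^-,S)$ with zero datum. Write the term with carrier zero in
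\begin{equation}\label{source}
F''(\varphi)(Q^-,S)+F'(\varphi)B[S]
\end{equation}
as $e^{i\vt_{-N}}\mathfrak s(t,y)$. Let $\kappa_a>0$ be the constant for which $|D|^a$ has the kernel $-\kappa_a|x|^{-1-a}$ off the origin. Define
$$
M(t)=\int\mathfrak s(t,y)\,dy,\qquad \cR S(t)=\kappa_a\nu\int_0^t(t-t')M(t')\,dt' .
$$

We call $g\in C[0,T_j]$ a {\em pulse of level $j$ with amplitude $z\neq0$} if
$$
\big|g(t)-ze^{-i\Omega^-_jt}e^{\lambda_j(t-\tau_j)}\psi(\lambda_j(t-\tau_j))\big|\leq|z|/100\qquad\mbox{on }[0,T_j].
$$

\begin{lemma}\label{lem:amp}
Let $2\leq j\leq n$.

{\rm(a)} We have $S[g]=\cO(q_+\|g\|_\infty e^{\lambda t})$ and $\|\cR S[g]\|_\infty\leq N^C\delta_{j-1}\delta_j^{-1}\|g\|_\infty$.

{\rm(b)} Let $j<n$, and let $g$ be a pulse of level $j+1$ with amplitude $z$. Then $\cR S[g]$ is a pulse of level $j$ whose amplitude has modulus $N^{O(1)}\delta_{j-1}\delta_j^{-1}|z|$.

{\rm(c)} If $j=n$, then $\cR S_*$ is a pulse of level $n$ whose amplitude has modulus $N^{O(1)}\delta_{n-1}\eps_n^{-1}$.
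\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{lem:pump} and the identity
\begin{equation}\label{balance}
\nu q_+q_-e^{\lambda\tau}=\delta_{j-1}/\delta_j .
\end{equation}
We prove (b) and (c) together. Let $S$ denote $S[g]$ or $S_*$.

{\em Reception.} By Lemma \ref{lem:free}, $\chi w^0=\cO(\lambda^{-2}\|g\|_\infty)$. Hence Lemma \ref{lem:block}(a), \eqref{pump} and \eqref{phases} give
$$
\mathcal Gg=2\sqrt\lambda\,q_+\big(e^{-iky}\beta\,\psi_+(t)e^{i\Omega^+t}g(t)+\cO(N^{-c}\|g\|_\infty)\big).
$$
On offsets $\pm k$ the operator $\cP-i\partial_t$ has size $\lambda$, and $\lambda T_{j+1}\leq N^{-c}$. It follows that
\begin{equation}\label{start}
S(T_{j+1})=\zeta\big(e^{-iky}\beta+\cO(N^{-c})\big),\qquad \zeta=-2i\sqrt\lambda\,q_+\int\psi_+e^{i\Omega^+t}g\,dt .
\end{equation}
Here $|\zeta|\sim\sqrt\lambda\,q_+|z|/\lambda_+$, by \eqref{match} and $\int e^r\psi(r)^2dr\geq2$. In case (c), the first formula in \eqref{start} holds with $\zeta=hp/2\pi=N^{O(1)}$.

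{\em Growth.} By the choice of $k$ and \eqref{mesh}, the operator $\tom(\pm k+D)+\lambda$ maps $\cO(\alpha)$ to $\cO(N^{-c}\lambda\alpha)$. Let $S^0$ solve the ordinary differential equation obtained from $\cP S^0=0$ by replacing $\tom(D)$ by $-\lambda$ and $\varphi$ by $\sqrt\lambda\beta e^{-i\lambda\beta^2t}$, with datum $\zeta e^{-iky}\beta$. The proof of Lemma \ref{lem:pump}(b) gives
$$
S^0=\cO(|\zeta|e^{\lambda t}),\qquad S-S^0=\cO(N^{-c}|\zeta|e^{\lambda t})\qquad\mbox{for }t\geq T_{j+1}.
$$
Write $S^0=e^{-i\lambda\beta^2t}(e^{iky}\alpha_++e^{-iky}\alpha_-)$. Then $i\dot\alpha_\pm=-\lambda\alpha_\pm+\lambda\beta^2(\alpha_\pm+\bar\alpha_\mp)$. So $\mathsf d=\alpha_-+\bar\alpha_+$ satisfies
$$
\ddot{\mathsf d}=\lambda^2(2\beta^2-1)\mathsf d,\qquad \mathsf d(0)=\zeta\beta,\qquad\dot{\mathsf d}(0)=i\lambda\zeta\beta .
$$
Hence $|\mathsf d|\leq|\zeta|\beta e^{\lambda t}$. As $\lambda t\to\infty$, the ratio $e^{-\lambda t}\mathsf d/\zeta$ tends to $\frac{1+i}2$ where $\beta=1$, and to $0$ elsewhere. By dominated convergence, for $t\geq\tau/2$,
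\begin{equation}\label{density}
\int(\bar\varphi S_-+\varphi\bar S_+)\,dy=\sqrt\lambda\,L\zeta e^{\lambda t}\Big(\frac{1+i}2|\{\psi=1\}|+o(1)\Big).
\end{equation}

{\em Emission.} By \eqref{phases}, the first term in \eqref{source} contributes
$$
2e^{-i\Omega^-t}\big[A^-(\bar\varphi S_-+\varphi\bar S_+)+\varphi S_-\overline{\tilde A^-}\,\big]
$$
to $\mathfrak s$. The second term is smaller by a factor $\lambda^{-2}$, by Lemma \ref{lem:free}(a). Put $\mathfrak m=e^{i\Omega^-t}M$. Lemma \ref{lem:block}(a) and \eqref{density} give
$$
\mathfrak m(t)=z_0\big(e^{\lambda(t-\tau)}\psi_-(t)+o(1)\big),\qquad z_0=(1+i)|\{\psi=1\}|\sqrt\lambda\,Lq_-\zeta e^{\lambda\tau}.
$$
The force of $B[S]$ is negligible for $t\leq\tau/2$. After that time, time derivatives of $S_\pm$ cost $\lambda$, by their equation. The same holds for $\varphi$, $\chi A^-$ and $\chi\tilde A^-$. Since time derivatives commute with $G$ on such forces, $|\partial_t^m\mathfrak m|\lesssim N^\theta\lambda^m|z_0|$ for every $\theta>0$.

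As $\lambda\leq N^{-c}\Omega^-$, three integrations by parts give
$$
\cR S(t)=-\kappa_a\nu(\Omega^-)^{-2}e^{-i\Omega^-t}\big(\mathfrak m(t)+o(1)z_0\big).
$$
This is a pulse of level $j$. The size of its amplitude follows from \eqref{balance}.
\end{proof}

\subsection{The earlier blocks}
Here $1\leq j\leq n+1$. On $[0,T_j]$ the blocks $i<j$ have had no time to amplify anything. Working in the original frame, let $V=V_j$ solve
$$
i\partial_tV=\varpi(D)V+F(V),\qquad V(0)=\mathsf A_h(v_0+\dots+v_{j-1}).
$$
For $j=n+1$ we omit the $n$-th seed from this datum. Put $X_0=0$, $\lambda_0=1$ and $\mathsf w(x)=\sum_{i<j}\langle x-X_i\rangle^{-1-a}$.

\begin{lemma}\label{lem:back}
The following hold on $[0,T_j]$.

{\rm(a)} We have $\|V\|_\infty^2\lesssim\lambda_{j-1}$ and $|V|+|\partial_xV|+|\partial_tV|\leq N^C\mathsf w$. The function $(\omega_h-\varpi)(D)V$ is negligible.

{\rm(b)} $E=\psi(D)V$ is a slow field of size $N\nu$, and $V-E=O(N^C\nu^3)$ in $H^1(|x-X|\leq2)$.

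{\rm(c)} Suppose that $|\partial_x^mW|\leq C_m\nu$ on $\R$ for all $m$. Let $w^V$ solve $i\partial_tw^V=\varpi(D)w^V+F'(V)(W+w^V)$ with zero datum. Then $|w^V|+|\partial_xw^V|\leq N^C\nu\mathsf w$, and $(\omega_h-\varpi)(D)w^V$ is negligible.
\end{lemma}

\begin{proof}
Let $N_*=N^{1-a/8}$ if $j\leq n$, and $N_*=N_n$ if $j=n+1$. All carriers in the datum are $O(N_*)$, and $hN_*\leq N^{-c}$. In the algebra with norm $\|\langle\xi/N_*\rangle^m\hat V\|_{L^1}$ the datum has size $O(\lambda_{j-1}^{1/2})$. Since $\lambda_{j-1}T_j\leq N^{-c}$, so does the solution.

Next we use the norms
$$
\|g\|_{(m)}=\sup_x\ \mathsf w(x)^{-1}\sum_{r\leq m}N_*^{-r}\|\partial^rg\|_{L^2(x,x+1)} .
$$
We have $\langle x\rangle^{-1-a}*\mathsf w\lesssim\mathsf w$. By a partition of unity and \eqref{kernel}, the propagator $e^{-it\varpi(D)}$ is bounded in these norms, and $\|\varpi(D)g\|_{(m)}\lesssim N_*^a\|g\|_{(m+1)}$. Also $\|F(V)\|_{(m)}\lesssim\lambda_{j-1}\|V\|_{(m)}$.

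Duhamel's formula and the equation now give $\|\partial_t^rV\|_{(m)}\lesssim N_*^{ar}$ and $\|w^V\|_{(m)}\lesssim\nu$. This proves (a), (c) and the first part of (b).

For the second part of (b), apply $1-\psi(D)$ to Duhamel's formula. The kernel now decays rapidly. On $|x-X|\leq X/2$ the datum vanishes, and $F(V)$ and its derivative are $O(N^C\nu^3)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Part (i) follows from Proposition \ref{prop:compact} and Proposition \ref{prop:unique} below. We prove part (ii).

\subsubsection*{\bf Choice of the seeds}
For $h=h_n$ define $g_j^{\rm lin}\in C[0,T_{j+1}]$ by
$$
g_n^{\rm lin}=0,\qquad g^{\rm lin}_{n-1}=\mu_n\cR_nS_*,\qquad g^{\rm lin}_{j-1}=\cR_jS_j[g_j^{\rm lin}]\quad\mbox{for }2\leq j<n .
$$
The operators here are real-linear and do not depend on any seed.

For odd $n$ we take $\mu_n=0$, so that all $g_j^{\rm lin}$ vanish. For even $n$ and $\mu_n>0$, Lemma \ref{lem:amp} shows that each $g_j^{\rm lin}$ with $j<n$ is a pulse of level $j+1$. Call its amplitude $z_j$, and choose $\mu_n$ so that $|z_1|=\delta_1$. Since $N_1\cdots N_j\leq N_j^C$, the same lemma gives
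\begin{equation}\label{zj}
|z_j|=N_j^{O(1)}\delta_j\quad\mbox{for }j<n,\qquad \mu_n=N_n^{O(1)}\eps_n .
\end{equation}
So \eqref{mu} holds, and the datum $v$ is now fixed.

\subsubsection*{\bf The long-range field}
Let $u=u_{h_n}$ be the exact solution of \eqref{lattice}. Define
$$
f_j=\cL_{\ell_j}(u-V_j),\qquad g_j(t)=-i\int_0^tf_j(t',0)\,dt' .
$$
We shall prove by downward induction that
\begin{equation}\label{induction}
\sup_{0\leq t\leq T_{j+1}}|g_j-g_j^{\rm lin}|\leq N_{j+1}^{-P/2}\delta_j\qquad\mbox{for }1\leq j\leq n .
\end{equation}

We first record a bound that holds whatever the blocks $i>j$ do. By Proposition \ref{prop:compact}, $F(u)$ is bounded in $L^1_h$. Since $v\in L^1$, the lattice Fourier transform of $u$ is bounded for $t\leq1$. Together with Lemma \ref{lem:back}, this gives
\begin{equation}\label{apriori}
|\hat f_j|\leq N_j^C\ell_j^{-a}\quad\mbox{on }[0,T_j],\qquad\operatorname{supp}\hat f_j\subset\{|\xi|\leq2/\ell_j\}.
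\end{equation}

\subsubsection*{\bf The approximate solution}
Let $2\leq j\leq n$ and assume \eqref{induction} for this $j$. We work on $[0,T_j]$, drop the index $j$, and put $\cE(t)=\eps e^{\lambda t}\lesssim N^{-3P}$.

Let $W$ solve $i\partial_tW=\cA_\ell W+f_j$ with zero datum, and extend it to $\R$ as a band-limited function. By \eqref{apriori} and \eqref{size2}, $W$ and all its $x$-derivatives are $O(\nu)$. Moreover, $W-g_j$ is a field of size
$$
N^C(X\ell^{-2-a}+\ell^{-1-2a})\leq N^{-2P}\delta .
$$
By \eqref{zj} and \eqref{induction}, $W$ is therefore a field of size $N^C\delta$ on $[0,T_{j+1}]$.

Let $E$ and $w^V$ be as in Lemma \ref{lem:back}. Put
$$
w=w[E+W],\qquad w'=w^\sharp[E]+w^\flat[W].
$$
If $j<n$, the seed has a far offset. In that case let $\Sigma$ be the solution \eqref{born} of $\cP\Sigma=0$ whose datum is the averaged seed, and let $S=S[g_j]$. If $j=n$, let $\Sigma=0$ and $S=S[g_n]+\mu_nS_*$. In both cases let $B=B[S]$. Up to factors $N^C$, the sizes of these waves are
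$$
w:\ \nu,\qquad w':\ q_+\nu,\qquad\Sigma:\ \eps,\qquad S:\ \cE,\qquad B:\ q_-\cE .
$$
After returning the waves to the original frame, we define
$$
r=w+w'+\Sigma+S+B,\qquad U=V+\Phi+W+w^V+r .
$$
On the lattice, $U(0)=\mathsf A_h(v_0+\dots+v_j)$.

The function $r$ solves the free equation with datum and force supported in $|x-X|\leq1$. By \eqref{kernel}, up to a negligible error,
\begin{equation}\label{decay}
|r|+|\partial_xr|\leq N^C(\nu+\cE)\langle x-X\rangle^{-1-a}.
\end{equation}

\subsubsection*{\bf Bounds for the residual}
Call an error {\em acceptable} if it is $O(N^{C-2P}\cE(t))$ in $H^1_h$. By \eqref{size1}, errors of size $N^C(\nu+\cE)^2$ are acceptable. We claim that the residual $\res$ of Lemma \ref{lem:stab} is acceptable. The equations for $V$, $\Phi$, $W$ and $w^V$ give
\begin{align*}
\res={}&\cL_\ell(\Phi+w^V+r)+(i\partial_t-\varpi(D))r\\
&-\big[F(U)-F(V)-F(\Phi)-F'(V)(W+w^V)\big].
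\end{align*}

The term $\cL_\ell\Phi$ is negligible, since no carrier of $\Phi$ vanishes. The operator $\cL_\ell$ maps $L^1_h$ to $H^1_h$ with norm $O(\ell^{-1/2-a})$. So $\cL_\ell(w^V+r)$ is acceptable, by Lemma \ref{lem:back}(c), \eqref{decay} and \eqref{size1}.

Now expand the bracket. On the support of $\Phi$ we have $V=E+O(N^C\nu^3)=O(N^C\nu)$ and $w^V=O(N^C\nu^2)$. By \eqref{decay}, $F'(V)r=O(N^C\nu(\nu+\cE))$. Hence the bracket equals $F'(\Phi)(E+W+r)$, up to an error $O(N^C(\nu+\cE)^2)$.

We pass to the frame of the pump and put $\Psi=\tilde E+\tilde W+w$. The force $\Gamma[W]$ is supported in $t\leq T_{j+1}$, where $W$ has size $N^C\delta$. Replacing $W$ by $g_j$ changes $\Gamma[W]$ by $O(N^{C-2P}q_+\delta)$. So does dropping the terms that contain $F'(Z)$. Since $q_+\delta=\eps$, it follows that $\Gamma[W]-\cP w^\flat[W]-\mathcal Gg_j$ is acceptable. Therefore, up to acceptable errors, $\res$ equals
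\begin{equation}\label{last}
\begin{split}
&F'(Z)\Psi+F''(\varphi)(Q^+,\Psi)+F''(\varphi)(Q^-,S)\\
&\qquad-\big(F'(\Phi)-F'(\varphi)\big)(\Psi+w'+\Sigma+S+B).
\end{split}
\end{equation}

Let $t\leq\tau/2$. Then $\varphi Q^-$ is negligible, and Lemma \ref{lem:block}(b) gives
$$
F'(\Phi)-F'(\varphi)=F'(Z)+F''(\varphi)(Q^+,\cdot)+O(N^C\nu)=O(N^{C-2P}).
$$
The terms with $\Psi$ cancel up to $O(N^C\nu^2)$. Since $w'$ does not meet $Z$, it contributes $O(N^Cq_+^2\nu)=O(N^C\nu^2)$. The waves $\Sigma$, $S$ and $B$ contribute $O(N^{C-2P}\cE)$.

Let $t\geq\tau/2$. Then $\cE\geq(\eps N^{-3P})^{1/2}\geq N^{3P}\nu$ by \eqref{size1}. So every term of \eqref{last} that contains $\Psi$, $w'$ or $\Sigma$ is acceptable. By \eqref{Phi1},
\begin{equation}\label{late}
F'(\Phi)-F'(\varphi)=F''(\varphi)(Q^-,\cdot)+O(N^{C-2P}).
\end{equation}
Hence the terms with $S$ cancel up to an acceptable error, and the term with $B$ is $O(N^Cq_-^2\cE)$. This proves the claim.

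\subsubsection*{\bf Comparison with the lattice solution}
We apply Lemma \ref{lem:stab} with $\Lambda=N^C$. By \eqref{pump} and Lemma \ref{lem:back}, we have $\|U\|_\infty^2\leq\lambda(1+N^{-c})$, and $|U|\leq N^C\nu$ for $|x|\geq\ell$.

The initial error consists of the blocks $i>j$. Block $i$ has $H^1_h$ norm at most $N_i^C$, and $\langle x/\ell\rangle^{-K}\lesssim N_i^{-K}$ on its support. So this error is negligible for large $K$. Thus $\Xi\leq N^{C-5P}$, and the lemma applies if $P$ is large.

Expanding $F(U)$ with the help of \eqref{late}, we obtain
\begin{equation}\label{Fu}
\begin{split}
F(u)={}&F(V_j)+F(\Phi_j)+F'(\varphi)S\\
&+\big[F''(\varphi)(Q^-,S)+F'(\varphi)B\big]+O(N_j^{C-5P})
\end{split}
\end{equation}
in $L^1_h(|x|\leq\ell_j)$, for $t\leq T_j$.

\subsubsection*{\bf The block $n+1$}
To start the induction, we show that \eqref{Fu} also holds for $j=n+1$, with $S=B=0$ and a suitable $\Phi_{n+1}$. In this step the parameters are those of level $n+1$.

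By the choice of $h_n$, we have $e^{ipx}=1$ on the lattice and $\int_0^1e^{iphr}dr=0$. The first fact aliases the pump and the receiver to the carrier $k$. The second shows that averaging reduces the amplitude of the pump to $O(\sqrt\lambda\,hk)=O(1)$. So on the lattice the averaged block, without its seed, is $e^{ik(x-X)}\cO(1)$. Note that $hk\leq N^{-c}$.

Let $\Phi_{n+1}$ be a Picard iterate of high order for $i\partial_t\Phi=\varpi(D)\Phi+F(\Phi)$ with this datum. Each step gains a factor $T$. The result has carrier $k$ and size $\cO(1)$. By \eqref{kernel}, it and its derivative are $O(N^C\langle x-X\rangle^{-1-a})$.

Take $U=V_{n+1}+\Phi_{n+1}$. By \eqref{apriori}, its residual is $O(N^C(\nu+\ell^{-1/2-a}))$. The two omitted seeds are $O(N^C\nu)$, and $\|U\|_\infty^2T\leq1$. Lemma \ref{lem:stab} now gives \eqref{Fu}.

\subsubsection*{\bf The field at the next block}
Suppose that \eqref{Fu} holds for some $2\leq j\leq n+1$, and write $N=N_j$. Let $K_t$ be the inverse Fourier transform of $\psi(\ell_{j-1}\xi)\omega_h(\xi)e^{-it\omega_h(\xi)}$. It satisfies
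$$
|K_t(x)|\lesssim(\ell_{j-1}+|x|)^{-1-a}\leq N^2\nu_j .
$$
Its symbol is $\psi(\ell_{j-1}\xi)(|\xi|^a+O(|\xi|^{2a}))$, and $X_j/\ell_{j-1}=N$. Hence \eqref{size2} gives
\begin{equation}\label{Kt}
K_t(x)=-\kappa_a\nu_j\big(1+O(N^{-P})\big)\qquad\mbox{for }|x-X_j|\leq1 .
\end{equation}
By Duhamel's formula, up to a negligible error,
\begin{align*}
f_{j-1}(t,0)={}&h\sum_xK_t(x)(u-V_{j-1})(0,x)\\
&-i\int_0^th\sum_xK_{t-t'}(x)\big[F(u)-F(V_{j-1})\big](t',x)\,dt' .
\end{align*}
By Poisson summation, waves with nonzero carriers contribute negligibly to these sums.

In the first sum, this disposes of the blocks $j-1$ and $j$, after aliasing where necessary. The only exceptions are the two seeds omitted when $j=n+1$, which contribute $O(N^C\nu_j^2)$. The blocks $i>j$ contribute $O(\nu_{j+1})$.

In the second sum, the region $|x|\geq\ell_j$ contributes $O(N^C\ell_j^{-1-a})$. The same holds for each explicit term in \eqref{Fu}. Next, $V_{j-1}+\Phi_{j-1}$ solves the problem for $V_j$ with errors $O(N^C\nu_{j-1})$ in the datum and in the equation. Since $\lambda_{j-1}T_j\leq1$, Gronwall's lemma gives
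$$
F(V_j)-F(V_{j-1})=F(\Phi_{j-1})+O(N^C\nu_{j-1})\qquad\mbox{in }L^1_h .
$$
The waves $F(\Phi_{j-1})$, $F(\Phi_j)$ and $F'(\varphi)S$ have no carrier zero. What remains is the term with carrier zero in \eqref{source}, which is supported in the pump and has size $N^{C-4P}$. By \eqref{Kt} and \eqref{size2}, we conclude that
$$
g_{j-1}=\cR_jS+O(N^{C-5P}\nu_j)=\cR_jS+O(N^{C-P}\delta_{j-1})\qquad\mbox{on }[0,T_j].
$$

For $j=n+1$ the term $\cR_jS$ is absent, and this proves \eqref{induction} for $g_n$. For $j\leq n$, Lemma \ref{lem:amp}(a) and the induction hypothesis give
$$
\|g_{j-1}-g_{j-1}^{\rm lin}\|_\infty\leq\big(N_j^CN_{j+1}^{-P/2}+N_j^{C-P}\big)\delta_{j-1}\leq N_j^{-P/2}\delta_{j-1}.
$$
The last inequality holds for large $P$, because $b>1$ and $C$ does not depend on $P$. This proves \eqref{induction}.

\subsubsection*{\bf Failure of convergence}
Given $T>0$, fix $j$ with $T_{j+1}<T$, and consider the numbers
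$$
\mathcal I(h)=\int_0^{\tau_{j+1}}(\cL_{\ell_j}u_h)(t,0)\,dt .
$$
For $h=h_n$ this equals $ig_j(\tau_{j+1})$ plus the same expression with $V_j$ in place of $u_h$. The latter converges as $n\to\infty$. Indeed, the datum of $V_j$ is the average of a fixed test function, so $V_j$ converges in $C([0,T_j];H^1)$ by Gronwall's lemma.

On the other hand, \eqref{induction} and \eqref{zj} show that for $n>j$
$$
|g_j(\tau_{j+1})|\leq N_{j+1}^{-P/2}\delta_j\quad(n\mbox{ odd}),\qquad |g_j(\tau_{j+1})|\geq N_j^{-C}\delta_j\quad(n\mbox{ even}).
$$
Since $P$ is large, $\mathcal I(h)$ has no limit as $h\to0^+$.

Let $K^*\in L^2$ be the inverse Fourier transform of $\psi(\ell_j\xi)|\xi|^a$. As $h\to0^+$,
$$
\mathcal I(h)-\int_0^{\tau_{j+1}}\!\!\int_\R K^*\,I_hu_h\,dx\,dt\longrightarrow0 .
$$
The family $I_hu_h$ is bounded in $L^\infty_tL^2_x$. Hence it cannot converge in $\mathcal D'((0,T)\times\R)$.

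Finally, $u_h$ depends continuously on $h>0$ as an element of $C([0,T];\ell^2(\Z))$. So $\mathcal I$ is bounded and continuous, and its set of limit points as $h\to0^+$ is connected. This set has more than one point, so it has the cardinality of the continuum. By Proposition \ref{prop:compact}, each of its points equals $\int_0^{\tau_{j+1}}\!\int K^*u$ for some finite-energy solution $u$ that is a limit of lattice solutions. Different points give solutions that differ on $[0,T]$.

Since $v_0\in C_0^\infty(\R)$ was arbitrary and $v-v_0=o(1)$ in $H^\sigma\cap L^4$, such data are dense. This proves Theorem \ref{thm:main}. \hfill$\blacksquare$

\begin{appendix}

\section{Compactness}\label{app:compact}

\begin{proof}[Proof of Proposition \ref{prop:compact}]
We follow \cite{KLS}, but without an $L^\infty$ bound. We use two facts from \cite[Section 3]{KLS}. First, $\omega_h(\xi)\sim|\xi|^a$ on $|\xi|\leq\pi/h$. Second, the maps $\mathsf A_h:H^s\to H^s_h$ and $I_h:H^s_h\to H^s$ are uniformly bounded. By convexity, both maps are also contractions in $L^2$ and $L^4$.

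Conservation of mass and energy therefore bounds $u_h$ in $H^s_h\cap L^4_h$, and $I_hu_h$ in $H^s\cap L^4$. Since $I_h$ commutes with $\omega_h(D)$, the derivative $\partial_tI_hu_h$ is bounded in $H^{-s}+L^{4/3}$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges to some $u$ in $C([0,T];L^2_{\rm loc})$ for every $T$. It then also converges in $C([0,T];L^3_{\rm loc})$.

The bound $\|u_h(\cdot+h)-u_h\|_{L^2_h}\lesssim h^s$ gives $\|I_hF(u_h)-F(I_hu_h)\|_{L^1}\lesssim h^s$. Also $\omega_h\to|\xi|^a$ locally uniformly. Hence $u$ solves \eqref{fnls}.

Since $\partial_tu$ lies in the dual of $H^s\cap L^4$, we may pair the equation with $u$. This gives $\|u(t)\|_2=\|v\|_2$. As $\|I_hu_h(t)\|_2\leq\|v\|_2$, the convergence is strong in $C([0,T];L^2)$. The lattice energy of $\mathsf A_hv$ tends to the energy of $v$; this is clear for test functions and follows in general by density. Lower semicontinuity then gives the energy inequality.
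\end{proof}

\section{Uniqueness for $s\geq\frac13$}

\begin{prop}\label{prop:unique}
For $\frac13\leq s\leq\frac12$, problem \eqref{fnls} has at most one solution in $L^\infty([0,T];H^s)$.
\end{prop}

\begin{proof}
Since $H^{1/3}\subset L^6$, we have $F(u)\in L^\infty_tL^2_x$. For two solutions $u,u'$, the function $Y=\|u-u'\|_2^2$ therefore satisfies
\begin{equation}\label{diff}
\dot Y\lesssim\int(|u|+|u'|)^2|u-u'|^2 .
\end{equation}

For $s=\frac12$ we use the argument of Vladimirov \cite{V}. The bound $\|u\|_r\lesssim\sqrt r\,\|u\|_{H^{1/2}}$ and H\"older's inequality give $\dot Y\leq CrY^{1-1/r}$ for all $r\geq2$. Thus $Y\leq(Ct)^r$. Letting $r\to\infty$ shows that $Y=0$ for $Ct<1$, and we iterate.

Let $\frac13\leq s<\frac12$. By \eqref{diff}, it suffices to show that $u\in L^4_tL^\infty_x$. By stationary phase on dyadic pieces, the kernel of $|D|^{s-1}e^{-it|D|^a}$ is $O(|t|^{-1/2})$. The $TT^*$ argument then gives the estimate (see \cite{KPV})
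\begin{equation}\label{strichartz}
\|e^{-it|D|^a}g\|_{L^4_tL^\infty_x}\lesssim\|g\|_{H^{(1-s)/2}},
\end{equation}
which holds for all $0<s<\frac12$. In our case $\frac{1-s}2\leq\frac13$.

For dyadic $M\geq1$ let $u_M=\psi(D/M)u$ and $A_M=\|u_M\|_{L^4([0,T];L^\infty)}$. In the spirit of \cite{KT}, we apply \eqref{strichartz} on subintervals. We choose them so that $\psi(D/M)F(u)$ has norm at most one in $L^1_tH^{1/3}$ on each. Summing fourth powers gives
$$
A_M^4\lesssim1+\|\psi(D/M)F(u)\|_{L^1_tH^{1/3}} .
$$
In particular, $A_M^2\lesssim M^{1/6}$.

Now write $F(u)=F(u_M)+\sum_{M'\geq M}(F(u_{2M'})-F(u_{M'}))$. The first term has $H^{1/3}$ norm $O(\|u_M\|_\infty^2)$. The term with index $M'$ has $L^2$ norm $O((M')^{-1/3}(\|u_{M'}\|_\infty^2+\|u_{2M'}\|_\infty^2))$. Hence
$$
A_M^4\lesssim1+\sum_{M'\geq M}(M/M')^{1/3}A_{M'}^2 .
$$
For $M_0\geq1$, the number $\mathsf S=\sup_MA_M^2\min\{1,(M_0/M)^{1/6}\}$ is finite. The last inequality gives $\mathsf S^2\lesssim1+\mathsf S$, uniformly in $M_0$. Letting $M_0\to\infty$, we find that $\sup_MA_M<\infty$. Thus $u\in L^4_tL^\infty_x$.
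\end{proof}

\end{appendix}

\end{document}
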